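# Calderón's problem for $C^\alpha$ conductivities with $\alpha>1/2$, and for $W^{s,3/s}$ conductivities with $s>6/7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $n\ge3$, the Dirichlet-to-Neumann map determines a scalar conductivity of Hölder class $C^\alpha$ for any $\alpha>1/2$. In dimension three it also determines a conductivity in the scale-invariant space $W^{s,3/s}$ for any $s>6/7$. From equal boundary data we build a kernel that solves the first equation in one variable and the second equation in the other. We then show that this kernel is the Green function of both.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded Lipschitz domain. A *conductivity* is a real measurable function $\gamma$ bounded above and below by positive constants. Its Dirichlet-to-Neumann map is defined by
$$\langle\Lambda_\gamma f,g\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v,$$
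where $u,v\in H^1(\Omega)$ have traces $f,g$ and $\operatorname{div}(\gamma\nabla u)=0$. Calderón's problem asks whether $\Lambda_\gamma$ determines $\gamma$.

### Previous results

Sylvester and Uhlmann [SU] proved uniqueness for smooth conductivities. Haberman and Tataru [HT] treated $C^1$ conductivities and Lipschitz conductivities with small logarithmic gradient. Nguyen and Spirn [NS] proved a variant of that result, and proved uniqueness in $W^{s,3/s}$ for $n=3$ and $s>3/2$.

Caro and Rogers [CR] then treated all Lipschitz conductivities. Haberman [H] reached $W^{1,n}$ for $n=3,4$, which is $s=1$ in the Nguyen–Spirn scale. Chen, Jiang, Liu and Tao [CJLT1] extended this to all dimensions.

The best uniqueness results known to me are the following.

* $W^{1,2}$, for all $n\ge3$ [CJLT2, Theorem 1.4].
* $W^{s,p}$ with $0<s<1$ and $s-n/p>\sqrt3-1$, hence $C^\alpha$ with $\alpha>\sqrt3-1\approx0.732$ [CJLT2, Theorem 1.3]. This improves M. Liu's exponent $0.8146\ldots$ for $n=3$ [L]. The exponent $11/16$ for $n=3$ is announced without proof in [CJLT2, Remark 1.4].

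Counterexamples have been given in $L^\infty$ for $n=3$ [O1], and in $W^{s,p}$ for $sp<1/2$ [CJLT2, Theorem 1.2].

### New results

**Theorem A.** *Let $n\ge3$ and $1/2<\alpha\le1$. If $\gamma_1,\gamma_2\in C^{0,\alpha}(\overline\Omega)$ are conductivities with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

**Theorem B.** *Let $n=3$ and $6/7<s\le2$. If $\gamma_1,\gamma_2\in W^{s,3/s}(\Omega)$ are conductivities with $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

By Sobolev embedding, Theorem A gives uniqueness in $W^{s,p}$ whenever $s-n/p>1/2$. It thus lowers both thresholds $\sqrt3-1$ and $11/16$ to $1/2$. This is also the lowest Hölder exponent at which unique continuation is known for the equation when $n\ge3$ [L, Theorem 1.2].

Theorem B takes the Nguyen–Spirn theorem below one derivative, in a class containing discontinuous functions. For $\alpha,s<1$ neither class is comparable with $W^{1,2}$. We do not claim that the thresholds are sharp.

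### Method and credits

Let $G_j$ be the Green function of $L_j=-\operatorname{div}\gamma_j\nabla$. The proof has three steps.

1. Carleman estimates with linear weights, even with a subexponential loss, continue the common exterior Green function to a kernel $K(x,y)$ on $\{x\ne y\}$. It satisfies $L_1K=0$ in $x$ and $L_2K=0$ in $y$ (Sections 3 and 4).
2. The kernel grows at most polynomially at the diagonal. In Theorem B this comes with the construction. In Theorem A it follows from a Carleman estimate for $\Delta_x-\Delta_y$ (Section 5).
3. A quadratic identity and a blow-up argument give $K=G_1=G_2$ (Section 6).

Continuing Green functions from the exterior is an idea of Lassas and Uhlmann [LU] in the analytic setting. Section 4 imitates the classical extension theorems for separately analytic functions. The equation for an intertwining kernel is familiar from Gel'fand–Levitan theory. I believe a mixed Green kernel also plays a role in the recent work [O2] on smooth metrics, but I have not consulted its proof and use no result from it.

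Section 3 uses the convexified weights of [CR], mollification of the coefficient as in [PPU, L], the norms of [HT], and averaging over directions as in [H].

## 2. Preliminaries

### Reduction to the whole space

By embedding, we may assume $\alpha<1$ in Theorem A (*case A*) and $s<1$ in Theorem B (*case B*). In case B put $p=3/s\in(3,7/2)$. Call a conductivity on $\mathbb R^n$ *admissible* if its logarithm has compact support and lies in $C^\alpha(\mathbb R^n)$ in case A, or in $W^{s,p}(\mathbb R^3)$ in case B.

We use boundary determination: for a conductivity in $W^{t,q}(\Omega)$ with $1<q<\infty$ and $t>1/q$, the map $\Lambda_\gamma$ determines the trace of $\gamma$ ([B]; [PV, Theorem 1.1(A)]). This covers both cases. So $\log\gamma_1-\log\gamma_2$ has zero trace, and its extension by zero has the same regularity.

Extend $\log\gamma_2$ to a bounded compactly supported function of the same class, and add this zero extension to extend $\log\gamma_1$. Write $B_R=B(0,R)$. After a dilation,
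$$\gamma_1,\gamma_2\text{ are admissible},\qquad \overline\Omega\subset B_1,\qquad \gamma_1=\gamma_2\text{ off }\Omega,\qquad\gamma_j=1\text{ off }B_1 .$$

We use standard scalar elliptic theory [GT, Chapter 8], [LSW]: Caccioppoli's inequality, local boundedness and Hölder continuity, the maximum principle, harmonic measure on balls, and interior $C^{1,\alpha}$ estimates for $C^\alpha$ coefficients. The inverse $G_j:\dot H^{-1}\to\dot H^1$ of $L_j$ has a symmetric kernel, continuous off the diagonal, with
$$G_j(x,y)\approx|x-y|^{2-n}.$$

Let $f\in C_c^\infty(\mathbb R^n\setminus\overline B_1)$. Replace $G_1f$ inside $\Omega$ by the $L_2$-solution with the same trace. Since $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, the resulting function solves $L_2u=f$ on $\mathbb R^n$. Therefore
$$G_1f=G_2f\ \text{ off }\Omega,\qquad G_1(x,y)=G_2(x,y)\ \text{ for }|x|,|y|>1. \tag{2.1}$$

### Shifting a Carleman estimate

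For $\sigma\ge1$ put $J=(\sigma^2-\Delta)^{1/2}$ on $\mathbb R^d$ and $\|w\|_{(t)}=\|J^tw\|_{L^2}$. The next lemma is a standard device; compare [ST].

**Lemma 1.** *Let $Q$ be a second-order operator with constant coefficients, and let $U\Subset U'$ be bounded open sets. Let $\Psi$ range over a bounded set of real functions in $C_c^\infty(\mathbb R^d)$, and put $Q_\sigma=e^{\sigma\Psi}Qe^{-\sigma\Psi}$. There is $\kappa_0$ with the following property. If $\sigma,\kappa\ge\kappa_0$ and*
$$\kappa\|w\|_{(1)}\le\|Q_\sigma w\|_{(0)}\qquad\text{for all }w\in C_c^\infty(U'),$$
*then $\kappa\|w\|_{(t)}\le4\|Q_\sigma w\|_{(t-1)}$ for $t\in\{0,\frac12\}$ and all $w\in H^{t+1}$ compactly supported in $U$.*

*Proof.* By mollification we may take $w$ smooth. Choose $\chi\in C_c^\infty(U')$ with $0\le\chi\le1$ and $\chi=1$ on $U$, and put $W=\chi J^{t-1}w$.

We use the pseudodifferential calculus with parameter [Sh, §9], in which symbols of order $m$ satisfy $|\partial_x^a\partial_\xi^b\,\cdot\,|\lesssim(\sigma+|\xi|)^{m-|b|}$. The commutator $[J^{t-1},\chi]$ has order $t-2$, and $[Q_\sigma,\chi J^{t-1}]$ has order $t$. Hence
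$$\|w\|_{(t)}\le\|W\|_{(1)}+C\sigma^{-1}\|w\|_{(t)},\qquad \kappa\|W\|_{(1)}\le\|Q_\sigma w\|_{(t-1)}+C\|w\|_{(t)} .$$
The last terms are absorbed when $\sigma$ and $\kappa$ are large. ∎

## 3. Estimates with linear weights

In case A put $\theta=2-2\alpha\in(0,1)$. We write $\ell(\tau)$ for any function of the form
$$\ell(\tau)=C\exp(C\tau^\theta)\quad\text{(case A)},\qquad \ell(\tau)=C\tau^C\quad\text{(case B)},$$
where $C$ may change from line to line.

**Proposition 2.** *Let $\gamma$ be admissible, $L=-\operatorname{div}\gamma\nabla$, and $R>0$. For almost every $\omega\in S^{n-1}$,*
$$\|e^{\tau\omega\cdot x}v\|_{H^1}\le\ell(\tau)\,\|e^{\tau\omega\cdot x}Lv\|_{H^{-1}} \tag{3.1}$$
*for all $\tau\ge1$ and all $v\in H^1(\mathbb R^n)$ supported in $\overline B_R$. The constants may depend on $\gamma$, $R$ and $\omega$.*

For $\tau$ in a bounded range, (3.1) follows from the energy estimate and Poincaré's inequality. So we consider only large $\tau$.

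### Proof in case A

Use the norms $\|\cdot\|_{(t)}$ with $\sigma=\tau$. Let $\varphi=\tau\omega\cdot x+N|x|^2/2$, where $N=C_0\tau^\theta$ and $C_0$ will be chosen large. For large $\tau$ we have $\tau/2\le|\nabla\varphi|\le2\tau$ on $B_{R+2}$.

The operator $\Delta_\varphi=e^\varphi\Delta e^{-\varphi}$ has symmetric part $\Delta+|\nabla\varphi|^2$ and antisymmetric part $-2\nabla\varphi\cdot\nabla-nN$. Their commutator is $4N(-\Delta+|\nabla\varphi|^2)$. Thus $\|\Delta_\varphi w\|_{(0)}^2\ge N\|w\|_{(1)}^2$ on $C_c^\infty(B_{R+2})$.

Lemma 1 gives $N^{1/2}\|w\|_{(0)}\le4\|\Delta_\varphi w\|_{(-1)}$ for $w\in H^1$ supported in $\overline B_R$. Pairing $\Delta_\varphi w$ with $w$ then gives
$$\|w\|_{(1)}\lesssim\|\Delta_\varphi w\|_{(-1)}+\tau\|w\|_{(0)}\lesssim C_0^{-1/2}\tau^\alpha\|\Delta_\varphi w\|_{(-1)}. \tag{3.2}$$

Let $\gamma_\tau$ be a mollification of $\gamma$ at scale $1/\tau$, and write $\gamma=\gamma_\tau(1+b)$. Then $|b|+\tau^{-1}|\nabla\gamma_\tau|\lesssim\tau^{-\alpha}$. With $w=e^\varphi v$ and $\nabla_\varphi=\nabla-\nabla\varphi$,
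$$-\gamma_\tau^{-1}e^\varphi Lv=\Delta_\varphi w+\nabla_\varphi\cdot(b\nabla_\varphi w)+(1+b)\nabla\log\gamma_\tau\cdot\nabla_\varphi w .$$
The last two terms have $\|\cdot\|_{(-1)}$ norm at most $C\tau^{-\alpha}\|w\|_{(1)}$. For $C_0$ large they are absorbed in (3.2). Removing the factors $\gamma_\tau^{-1}$ and $e^{N|x|^2/2}$, and passing to the usual Sobolev norms, costs a factor $\ell(\tau)$. ∎

### Proof in case B

**Notation.** Let $h=\log\gamma=\sum_{\lambda\ge1}h_\lambda$ be a dyadic Littlewood–Paley decomposition with real pieces. The numbers $c_\lambda=\lambda^s\|h_\lambda\|_p$ satisfy $\sum c_\lambda^p<\infty$. For dyadic $T$ and $\tau\in[T,2T]$, put
$$H=\sum_{\lambda\le T}h_\lambda,\qquad r=h-H,\qquad m=|r|+T^{-1}|\nabla H| .$$
Then $\|H\|_\infty+\|m\|_\infty\lesssim1$ and $\|m\|_p=o(T^{-s})$. Since $p<4$ and $sp=3$,
$$\|m\|_4=o(T^{-3/4}). \tag{3.3}$$

Let $P(\xi)=|\xi|^2-\tau^2+2i\tau\omega\cdot\xi$. It vanishes on the circle $\Sigma$ of radius $\tau$ in $\omega^\perp$. Put
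$$\|w\|_*^2=\int(|P|+\tau)|\hat w|^2 .$$
Fix a large constant $C_0\ge4$, and split $w=w_l+w_h$ into its frequencies $|\xi|\le C_0T$ and $|\xi|>C_0T$. Then $\|w_h\|_*\approx\|\nabla w_h\|_2$.

Split $w_l=\sum_\mu w_\mu$ further according to the sets
$$S_\mu=\{|\xi|\le C_0T:\ \mu\le1+\operatorname{dist}(\xi,\Sigma)<2\mu\},\qquad \mu\text{ dyadic},\quad 1\le\mu\lesssim T .$$
We have $|S_\mu|\lesssim\mu^2T$ and $\|w_\mu\|_*^2\approx T\mu\|w_\mu\|_2^2$. For $\mu\le\nu$ it follows that
$$\|w_\mu w_\nu\|_2\le\|w_\mu\|_\infty\|w_\nu\|_2\lesssim T^{-1/2}(\mu/\nu)^{1/2}\|w_\mu\|_*\|w_\nu\|_* .$$
Summing by Schur's test gives
$$\|w_l\|_4\lesssim T^{-1/4}\|w\|_*. \tag{3.4}$$

**A bilinear estimate, uniform in $\tau$.** Let $\mu\le\nu$ and $\lambda\lesssim T$. Let $|k|\approx\lambda$, or $|k|\lesssim1$ if $\lambda=1$. We claim that
$$|S_\mu\cap(S_\nu-k)|\lesssim V_{\mu\nu\lambda}:=\mu^2T(\nu/\lambda)^{1/2}. \tag{3.5}$$

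This is trivial if $\nu\ge c\lambda$, for any fixed small $c$. Otherwise, denote projection onto $\omega^\perp$ by a prime. If $\xi$ lies in the intersection, then
$$|k\cdot\omega|\le4\nu,\qquad |k'|\approx\lambda,\qquad |\xi'|\approx T,\qquad \big|2\xi\cdot k+|k|^2\big|\lesssim T\nu .$$
For fixed $\xi\cdot\omega$ and $|\xi'|$, the cosine of the angle between $\xi'$ and $k'$ is thus confined to an interval of length $O(\nu/\lambda)$. So the angle lies in a set of measure $O((\nu/\lambda)^{1/2})$, which proves (3.5).

Let $\tilde P_\lambda$ be a fattened Littlewood–Paley projection. The function $\tilde P_\lambda(w_\mu\bar z_\nu)$ has $L^1$ norm $\lesssim\|w_\mu\|_2\|z_\nu\|_2$. By (3.5) and Cauchy–Schwarz, its $L^2$ norm is $\lesssim V_{\mu\nu\lambda}^{1/2}\|w_\mu\|_2\|z_\nu\|_2$. Its frequencies satisfy $|k\cdot\omega|\le4\nu$.

Let $\Pi^\omega_\nu$ have symbol $\psi(k\cdot\omega/4\nu)$, where $\psi\in C_c^\infty(\mathbb R)$ equals $1$ on $[-1,1]$. Hölder's inequality gives
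$$\Big|\int h_\lambda w_\mu\bar z_\nu\Big|\lesssim V_{\mu\nu\lambda}^{1/p}\,\|\Pi_\nu^\omega h_\lambda\|_p\,\|w_\mu\|_2\|z_\nu\|_2 .$$
The case $\mu>\nu$ is symmetric, and $\int h_\lambda w_l\bar z_l=0$ unless $\lambda\lesssim T$. Hence
$$\sum_\lambda\lambda^2\Big|\int h_\lambda w_l\bar z_l\Big|\lesssim e_T(\omega)\|w\|_*\|z\|_*, \tag{3.6}$$
where
$$e_T(\omega)=\sum_{\lambda\lesssim T}\ \sum_{\mu\le\nu\lesssim T}\frac{\lambda^2V_{\mu\nu\lambda}^{1/p}}{T(\mu\nu)^{1/2}}\,\|\Pi_\nu^\omega h_\lambda\|_p$$
does not depend on $\tau\in[T,2T]$.

We have
$$\int_{S^2}\|\Pi_\nu^\omega\tilde P_\lambda f\|_p^p\,d\omega\lesssim\frac\nu\lambda\|f\|_p^p .$$
Indeed, for exponent $2$ this is Plancherel's theorem, and we interpolate with the uniform $L^\infty$ bound. Since $2/p>1/2$ and $7/(2p)>1$,
$$\begin{aligned}
\|e_T\|_{L^p(S^2)}&\lesssim\sum_{\lambda\lesssim T}\lambda^{2-\frac3{2p}}\,T^{\frac1p-1}\|h_\lambda\|_p\sum_{\mu\le\nu\lesssim T}\mu^{\frac2p-\frac12}\nu^{\frac3{2p}-\frac12}\\
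&\lesssim\sum_{\lambda\lesssim T}(\lambda/T)^{2-3s/2}c_\lambda .
\end{aligned}$$
By Young's inequality, $\sum_T\int e_T^p\,d\omega<\infty$. So $e_T(\omega)\to0$ for almost every $\omega$. Fix such an $\omega$.

**Coercivity.** Define
$$\mathcal B(w,z)=\int e^r\big(\nabla w-\tau\omega w-\tfrac12w\nabla H\big)\cdot\overline{\big(\nabla z+\tau\omega z-\tfrac12z\nabla H\big)} .$$
For $r=H=0$ this is $\mathcal B_0(w,z)=\int P\,\hat w\,\overline{\hat z}$. Put $w^\sharp=|\nabla w|+T|w|$.

The integrand of $\mathcal B-\mathcal B_0$ is $O(m\,w^\sharp z^\sharp)$. By (3.3) and (3.4), the terms $\mathcal B(w_l,z_h)$ and $\mathcal B(w_h,z_l)$ are therefore $o(1)\|w\|_*\|z\|_*$.

Expanding to first order in $r$ and $\nabla H$ gives
$$\begin{aligned}
(\mathcal B-\mathcal B_0)(w_l,z_l)={}&\int r\,(\nabla-\tau\omega)w_l\cdot\overline{(\nabla+\tau\omega)z_l}+\frac12\int(\Delta H)w_l\bar z_l\\
&+O\Big(\int m^2w_l^\sharp z_l^\sharp\Big).
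\end{aligned}$$
This is also $o(1)\|w\|_*\|z\|_*$. For the first term use (3.6) with $\lambda>T$. For the second use (3.6) with $\lambda^{-2}\Delta h_\lambda$ in place of $h_\lambda$, which is allowed by Bernstein's inequality. For the third use (3.3) and (3.4).

Finally, if $C_0$ is large enough,
$$\operatorname{Re}\mathcal B(w_h,w_h)=\int e^r\big(|\nabla w_h-\tfrac12w_h\nabla H|^2-\tau^2|w_h|^2\big)\gtrsim\|\nabla w_h\|_2^2 .$$

Now let $w=e^{\tau\omega\cdot x+H/2}v$. Define $z$ by $\hat z_l=(P/|P|)\hat w_l$ and $z_h=w_h$. Then
$$\operatorname{Re}\mathcal B(w,z)\ge c\int|P||\hat w|^2-o(1)\|w\|_*^2 .$$
Because $w$ is supported in $\overline B_R$, we have $\int_{|\xi\cdot\omega|<\delta}|\hat w|^2\lesssim\delta R\|w\|_2^2$. Taking $\delta$ small shows that $\int|P||\hat w|^2\gtrsim\|w\|_*^2$. So for large $T$,
$$\|w\|_*^2\lesssim|\mathcal B(w,z)|=\big|\langle e^{\tau\omega\cdot x-H/2}Lv,\bar z\rangle\big| .$$
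Since $\|z\|_{H^1}=\|w\|_{H^1}\lesssim T\|w\|_*$ and $\|e^{\pm H/2}\|_{W^{1,\infty}}\lesssim T$, we obtain (3.1). ∎

### Unique continuation

**Corollary 3.** *Let $\gamma$ be admissible. A solution of $Lu=0$ on a connected open set that vanishes on a nonempty open subset vanishes identically.*

*Proof.* Otherwise there is a ball $B'=B(c,\rho)$, with closure in the domain, on which $u=0$ and whose boundary contains a point $x_0\in\operatorname{supp}u$.

Let $I$ be inversion in $\partial B'$. Near $x_0$, the function $\tilde u=u\circ I$ is supported in $\overline{B'}$. It solves the equation with conductivity $(\rho/|x-c|)^{2n-4}\,\gamma\circ I$, which agrees near $x_0$ with an admissible conductivity. Call the corresponding operator $\tilde L$.

Let $\chi$ be a cutoff with small support, equal to $1$ near $x_0$. Then $\tilde L(\chi\tilde u)$ is supported in a compact subset of $\overline{B'}\setminus\{x_0\}$. For some $\delta>0$ and all $\omega$ close to the outer normal at $x_0$, we have $\omega\cdot(x-x_0)<-2\delta$ on this set.

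Apply (3.1) with such an $\omega$ and let $\tau\to\infty$. Since $\ell(\tau)e^{-\delta\tau}\to0$, we get $\chi\tilde u=0$ where $\omega\cdot(x-x_0)>-\delta$. This contradicts $x_0\in\operatorname{supp}u$. ∎

## 4. The mixed Green kernel

In case A put $\beta=\theta/(1-\theta)$.

**Proposition 4.** *There is a real continuous function $K$ on $\{(x,y)\in\mathbb R^{2n}:x\ne y\}$ such that:*

1. *$L_1K(\cdot,y)=0$ off $y$, and $L_2K(x,\cdot)=0$ off $x$.*
2. *$K(x,y)=G_2(x,y)$ if $|x|>1$, and $K(x,y)=G_1(x,y)$ if $|y|>1$.*
3. *For $|x-y|\le1$, we have $|K|\le C\exp(C|x-y|^{-\beta})$ in case A, and $|K|\le C|x-y|^{-C}$ in case B.*

*Proof.* For $|y|>1$ put $K(\cdot,y)=G_1(\cdot,y)$. By (2.1) this is consistent with property 2.

Now let $|y|\le1$. Choose $\omega$ such that (3.1) holds for $(L_1,\omega)$ and for $(L_2,-\omega)$, with $R=2$. Put $t(x)=\omega\cdot(x-y)$. All constants below are uniform in $y$.

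*Approximate kernels.* For $f\in C_c^\infty(\mathbb R^n\setminus\overline B_2)$ let $u_j=G_jf$. By (2.1), $u_2-u_1$ is supported in $B_1$, and
$$L_2(u_2-u_1)=\operatorname{div}\big((\gamma_2-\gamma_1)\nabla u_1\big).$$
Apply (3.1) to $u_2-u_1$, and then the local boundedness estimate to $u_2$ on $B(y,1/\tau)$. This gives
$$|u_2(y)|\le\ell(\tau)\,\|e^{-\tau t}(u_1,\nabla u_1)\|_{L^2(B_2)} .$$

By the Hahn–Banach theorem there are a function $f_\tau$ and a vector field $F_\tau$, vanishing off $B_2$, such that
$$\|e^{\tau t}(f_\tau,F_\tau)\|_2\le\ell(\tau),\qquad u_2(y)=\int(f_\tau u_1+F_\tau\cdot\nabla u_1)\quad\text{for all such }f .$$
Put $K_\tau=G_1(f_\tau-\operatorname{div}F_\tau)$. By symmetry of $G_1$, the last identity says that $K_\tau=G_2(\cdot,y)$ off $\overline B_2$.

*Convergence on a half-space.* The difference $K_{\tau+1}-K_\tau$ is supported in $\overline B_2$. So (3.1) for $L_1$ gives
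$$\|e^{\tau t}(K_{\tau+1}-K_\tau)\|_{H^1}\le\ell(\tau).$$
Hence $K_1,K_2,\dots$ converge in $H^1_{\rm loc}(\{t>0\})$ to a function $K^\omega$. It is an $L_1$-solution, because $(f_\tau,F_\tau)\to0$ in $L^2_{\rm loc}(\{t>0\})$.

For $0<\delta\le1$,
$$\|K^\omega\|_{L^2(B_4\cap\{t>\delta\})}\lesssim\sum_{\tau=1}^\infty\ell(\tau)e^{-\delta\tau}.$$
The sum is at most $C\exp(C\delta^{-\beta})$ in case A, and at most $C\delta^{-C}$ in case B.

*Gluing.* Choose finitely many such $\omega$, so that every unit vector $e$ has $\omega\cdot e\ge1/2$ for one of them. Two of the half-spaces are either disjoint or meet in an unbounded convex open set. There the two functions agree outside $\overline B_2$, and hence everywhere by Corollary 3.

This defines an $L_1$-solution $K(\cdot,y)$ on $\mathbb R^n\setminus\{y\}$. It equals $G_2(\cdot,y)$ on $\{|x|>1\}$ by analyticity. Local boundedness gives property 3.

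*Continuity.* Let $y_k\to y$. By interior estimates, every subsequence of $K(\cdot,y_k)$ has a further subsequence converging locally uniformly off $y$ to an $L_1$-solution. The limit equals $G_2(\cdot,y)$ near infinity, so it is $K(\cdot,y)$ by Corollary 3. Thus $K$ is continuous. By Caccioppoli's inequality, $y\mapsto K(\cdot,y)$ is also continuous into $H^1_{\rm loc}$ away from the pole.

*The equation in $y$.* Let $B'$ be a ball, let $y_0\in B'$, and let $\varpi$ be the $L_2$-harmonic measure of $B'$ at $y_0$. Then
$$K(x,y_0)=\int_{\partial B'}K(x,y)\,d\varpi(y)\qquad\text{for }x\notin\overline{B'}. \tag{4.1}$$
Indeed, both sides are $L_1$-solutions on the connected set $\mathbb R^n\setminus\overline{B'}$, and they agree for large $|x|$, where $K=G_2$. This mean value property shows that $K(x,\cdot)$ is an $L_2$-solution off $x$. ∎

## 5. Polynomial growth in the Hölder case

**Proposition 5.** *In case A too, $|K(x,y)|\le C|x-y|^{-C}$ for $0<|x-y|\le1$.*

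In this section the norms $\|\cdot\|_{(t)}$ are taken on $\mathbb R^{2n}$ with parameter $\sigma$. Constants are independent of $\sigma\ge1$ and of the scale $\varepsilon\in(0,1/16]$ introduced below.

### Step 1: products

For $m\in C^\alpha$,
$$\|mv\|_{(\pm1/2)}\lesssim\big(\|m\|_\infty+\sigma^{-\alpha}[m]_\alpha\big)\|v\|_{(\pm1/2)}. \tag{5.1}$$
For $\sigma=1$ and the plus sign, this follows from the Gagliardo formula for the $H^{1/2}$ norm, since $\alpha>1/2$. Scaling and duality give the other cases.

For $h\in C^\alpha$ and $v\in H^{1/2}$ we may therefore define
$$(\partial h)v=\partial(hv)-h\,\partial v\in H^{-1/2}.$$
This product commutes with multiplication by smooth functions, and
$$\|(\partial h)v\|_{(-1/2)}\lesssim\sigma^{-\alpha}[h]_\alpha\|v\|_{(1/2)}. \tag{5.2}$$
To prove (5.2), let $h_\sigma$ be a mollification of $h$ at scale $1/\sigma$. For $h_\sigma$ use $|\nabla h_\sigma|\lesssim\sigma^{1-\alpha}[h]_\alpha$. For $h-h_\sigma$ use (5.1).

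### Step 2: the equations near the diagonal

Interior estimates in each variable show that $K$ is locally Lipschitz off the diagonal. By Fubini's theorem it solves
$$\operatorname{div}_{x,y}\big(\gamma_1(x)\gamma_2(y)\nabla_{x,y}K\big)=0 \tag{5.3}$$
there. So $K\in C^{1,\alpha}_{\rm loc}\subset H^{3/2}_{\rm loc}$ off the diagonal.

Put $K_\varepsilon(X,Z)=K(X+\varepsilon Z,\,X-\varepsilon Z)$ for $Z\neq0$, and set
$$D=(\varepsilon\nabla_X,\nabla_Z),\qquad D_1=\tfrac12(\varepsilon\nabla_X+\nabla_Z),\qquad D_2=\tfrac12(\varepsilon\nabla_X-\nabla_Z).$$
The functions $h_1=\log\gamma_1(X+\varepsilon Z)$ and $h_2=\log\gamma_2(X-\varepsilon Z)$ are bounded in $C^\alpha(\mathbb R^{2n})$ uniformly in $\varepsilon$. They satisfy $D_jh_j=\varepsilon\nabla_Xh_j$.

The two equations for $K$ read $D_j\cdot(e^{h_j}D_jK_\varepsilon)=0$. Multiplying by $e^{-h_j}$ gives
$$D_j\cdot D_jK_\varepsilon=-\varepsilon b_j,\qquad b_j:=\nabla_Xh_j\cdot D_jK_\varepsilon .$$
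To justify the product rule used here, approximate $\log\gamma_j$ by smooth functions in $C^{\alpha'}$, where $1/2<\alpha'<\alpha$, and apply (5.1) and (5.2).

Let $Q=\nabla_X\cdot\nabla_Z$. Subtracting and adding the two equations, we obtain
$$QK_\varepsilon=b_2-b_1,\qquad D\cdot DK_\varepsilon=-2\varepsilon(b_1+b_2). \tag{5.4}$$

### Step 3: a Carleman estimate for $Q$

Fix $q$ so large that the numbers $a=4^q-2^q-1$ and $b=2^q+1$ satisfy
$$\frac a{2b}>4^\beta. \tag{5.5}$$
Let
$$U=\{|X|<5,\ \tfrac18<|Z|<8\},\qquad U'=\{|X|<6,\ \tfrac19<|Z|<9\}.$$
Choose $\Psi\in C_c^\infty$ such that, on $U'$,
$$\Psi=f(Z)+\frac\eta2|X|^2,\qquad f(Z)=-|Z|^{-q}.$$
The constant $\eta\in(0,1/36]$ is fixed below.

On $U'$, the operator $Q_\sigma=e^{\sigma\Psi}Qe^{-\sigma\Psi}$ has symmetric and antisymmetric parts
$$\mathcal S=Q+\sigma^2\eta X\cdot\nabla f,\qquad\mathcal A=-\sigma(\nabla f\cdot\nabla_X+\eta X\cdot\nabla_Z).$$
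Let $f''$ be the Hessian of $f$. Computing $[\mathcal S,\mathcal A]$ gives, for real $w\in C_c^\infty(U')$,
$$\begin{aligned}
\|Q_\sigma w\|_2^2={}&\|\mathcal Sw\|_2^2+\|\mathcal Aw\|_2^2+\sigma\int f''(\nabla_Xw,\nabla_Xw)+\sigma\eta\|\nabla_Zw\|_2^2\\
&+\sigma^3\eta\int\big(|\nabla f|^2+\eta f''(X,X)\big)w^2 .
\end{aligned}$$

The form $f''$ is positive definite on the orthogonal complement of $\nabla f$. So $f''(\xi,\xi)\ge c|\xi|^2-C_1(\nabla f\cdot\xi)^2$ on $U'$. Moreover,
$$\|\nabla f\cdot\nabla_Xw\|_2^2\le2\sigma^{-2}\|\mathcal Aw\|_2^2+72\eta^2\|\nabla_Zw\|_2^2 .$$
Fix $\eta$ so small that $72C_1\eta\le1/2$ and that $|\nabla f|^2+\eta f''(X,X)$ has a positive lower bound on $U'$. Then $\|Q_\sigma w\|_2^2\gtrsim\sigma\|w\|_{(1)}^2$ for $\sigma\ge2C_1$.

By Lemma 1, for large $\sigma$ and all $w\in H^{3/2}$ compactly supported in $U$,
$$\sigma^{1/2}\|w\|_{(1/2)}\lesssim\|Q_\sigma w\|_{(-1/2)}. \tag{5.6}$$

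### Step 4: absorbing the coefficients

Fix $\chi\in C_c^\infty(U)$ equal to $1$ near $\{|X|\le4,\ \frac14\le|Z|\le4\}$. Put
$$w=e^{\sigma\Psi}\chi K_\varepsilon,\qquad\mathcal N=\sigma\|w\|_{(1/2)}+\|Dw\|_{(1/2)}<\infty,$$
and collect the cutoff errors in
$$\mathcal R=\|e^{\sigma\Psi}[Q,\chi]K_\varepsilon\|_{(-1/2)}+\|e^{\sigma\Psi}[D\cdot D,\chi]K_\varepsilon\|_{(1/2)}+\|e^{\sigma\Psi}K_\varepsilon D\chi\|_{(1/2)} .$$

Since $e^{\sigma\Psi}\chi DK_\varepsilon=Dw-\sigma wD\Psi-e^{\sigma\Psi}K_\varepsilon D\chi$, estimate (5.2) gives
$$\|e^{\sigma\Psi}\chi b_j\|_{(-1/2)}\lesssim\sigma^{-\alpha}(\mathcal N+\mathcal R). \tag{5.7}$$
The first equation in (5.4), together with (5.6), now yields
$$\sigma\|w\|_{(1/2)}\lesssim\sigma^{1/2-\alpha}\mathcal N+\sigma^{1/2}\mathcal R. \tag{5.8}$$

The second equation in (5.4) can be written as
$$(\sigma^2-D\cdot D)w=\sigma F_0+D\cdot F_1+\varepsilon F_2,$$
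where
$$\begin{aligned}
F_0&=(\sigma+D\cdot D\Psi+\sigma|D\Psi|^2)w-\sigma^{-1}e^{\sigma\Psi}[D\cdot D,\chi]K_\varepsilon,\\
F_1&=-2\sigma wD\Psi,\\
F_2&=2e^{\sigma\Psi}\chi(b_1+b_2).
\end{aligned}$$
Let $E$ be the length of the symbol of $D$. The symbol of $\varepsilon J$ is at most $(\sigma^2+E^2)^{1/2}$. So Plancherel's theorem and (5.7) give
$$\begin{aligned}
\|Dw\|_{(1/2)}&\le\|F_0\|_{(1/2)}+\|F_1\|_{(1/2)}+\|F_2\|_{(-1/2)}\\
&\lesssim\sigma\|w\|_{(1/2)}+\sigma^{-\alpha}\mathcal N+\mathcal R .
\end{aligned}$$

With (5.8), this shows that $\mathcal N\lesssim\sigma^{1/2-\alpha}\mathcal N+\sigma^{1/2}\mathcal R$. Because $\alpha>1/2$, there is $\sigma_0$, independent of $\varepsilon$, such that
$$\mathcal N\lesssim\sigma^{1/2}\mathcal R\qquad\text{for }\sigma\ge\sigma_0. \tag{5.9}$$

### Step 5: a three-shell inequality

Let $V=\{|X|<4,\ \frac12<|Z|<2\}$. For $k\ge2$ and $\varepsilon=4^{-k}$, put
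$$A_k=\varepsilon^{-n}+\|K_\varepsilon\|_{H^{1/2}(V)}+\|DK_\varepsilon\|_{H^{1/2}(V)} .$$
By Proposition 4 and the $C^{1,\alpha}$ estimate for (5.3),
$$0\le\log A_k\le C4^{\beta k}. \tag{5.10}$$

Let $k\ge3$. The support of $\nabla\chi$ is covered by three open subsets of $U$. On each we bound the $H^{1/2}$ norms of $K_\varepsilon$ and $DK_\varepsilon$.

* On $\{|X|<4,\ \frac18<|Z|<\frac14\}$ they are $\lesssim A_{k+1}$, because $K_\varepsilon(X,Z)=K_{\varepsilon/4}(X,4Z)$. Here $\Psi\le\frac12-4^q$.
* On $\{|X|<4,\ 4<|Z|<8\}$ they are $\lesssim A_{k-1}$, because $K_\varepsilon(X,Z)=K_{4\varepsilon}(X,Z/4)$. Here $\Psi\le\frac12$.
* On $U\cap\{|X|>3\}$ we have $|x|,|y|>2$, so $K=G_1$ is harmonic in both variables. The norms are $\lesssim\varepsilon^{-n}\lesssim A_{k-1}$. Again $\Psi\le\frac12$.

The commutator $[D\cdot D,\chi]K_\varepsilon$ involves only $K_\varepsilon$ and $DK_\varepsilon$. The operator $[Q,\chi]$ has order one, so it maps $H^{1/2}$ to $H^{-1/2}$. A fixed partition of unity therefore gives
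$$\mathcal R\lesssim\sigma^Ce^{\sigma/2}\big(e^{-4^q\sigma}A_{k+1}+A_{k-1}\big).$$

On $V$ we have $\chi=1$ and $\Psi\ge-2^q$, so $A_k\lesssim A_{k-1}+\sigma^Ce^{2^q\sigma}\mathcal N$. By (5.9) there is $C_2\ge1$ such that
$$A_k\le C_2\big(e^{-a\sigma}A_{k+1}+e^{b\sigma}A_{k-1}\big)\qquad\text{for all }k\ge3,\ \sigma\ge\sigma_0. \tag{5.11}$$

Put $d_k=\log(A_k/A_{k-1})$, and let $d_*$ be a sufficiently large constant. Suppose $d_k\ge d_*$ for some $k\ge3$. Take $\sigma=(d_k-\log2C_2)/b\ge\sigma_0$. The second term on the right of (5.11) then equals $A_k/2$, so
$$d_{k+1}\ge a\sigma-\log2C_2\ge\frac a{2b}\,d_k .$$
By induction, $\log A_{k+i}\ge d_{k+i}\ge(a/2b)^id_*$ for all $i$. This contradicts (5.5) and (5.10).

Hence $d_k<d_*$ for all $k$, and $A_k\le C^k$. So the $L^2$ norm of $K$ on $\{|x+y|<8,\ \varepsilon<|x-y|<4\varepsilon\}$ is bounded by a fixed power of $1/\varepsilon$. Local boundedness for (5.3) proves Proposition 5 when $|x|,|y|\le1$. At all other points $K$ equals $G_1$ or $G_2$. ∎

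## 6. Proof of Theorems A and B

In both cases $K$ now grows at most polynomially at the diagonal. In both cases the $\gamma_j$ also have vanishing mean oscillation. In case B this follows from the fractional Poincaré inequality, since $sp=3$.

### A quadratic identity

Let $u$ be an $L_1$-solution on an open set $O\ni y$, and let $v$ be an $L_1$-solution on $O\setminus\{y\}$. Put
$$[u,v]_y=\int\gamma_1\nabla\chi\cdot(u\nabla v-v\nabla u),$$
where $\chi\in C_c^\infty(O)$ equals $1$ near $y$. The weak equations show that this does not depend on $\chi$.

Taking $\chi=1$ on a large ball and using Proposition 4(2), we get
$$[1,K(\cdot,y)]_y=\int\gamma_2\nabla\chi\cdot\nabla G_2(\cdot,y)=1 .$$

Suppose that $|K(x,y)|\lesssim|x-y|^{2-n}$ for $x$ near $y$. Taking $\chi$ at scale $r$ and using Caccioppoli's inequality, we get
$$\big|[u-u(y),K(\cdot,y)]_y\big|\lesssim\sup_{B(y,Cr)}|u-u(y)|\longrightarrow0\qquad(r\to0).$$
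Thus
$$|K(\cdot,y)|\lesssim|\cdot-y|^{2-n}\quad\Longrightarrow\quad[u,K(\cdot,y)]_y=u(y). \tag{6.1}$$

We claim that, for all $y\ne y'$,
$$[K(\cdot,y'),K(\cdot,y)]_y=G_2(y,y'). \tag{6.2}$$
Locally in $y$ we may keep $\chi$ fixed. So (4.1) shows that the left side is an $L_2$-solution in $y\in\mathbb R^n\setminus\{y'\}$. For $|y|>1$ we have $K(\cdot,y)=G_1(\cdot,y)$, and by (6.1) the left side equals $K(y,y')=G_2(y,y')$. Corollary 3 now gives (6.2).

### A Liouville lemma

Let $\Gamma$ be the fundamental solution of $-\Delta$. Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and write $\chi_y=\chi(\cdot-y)$.

**Lemma 6.** *Let $\mathcal K$ be real, continuous and harmonic in each variable on $\{|x-y|>1/2\}$, with $|\mathcal K|\lesssim|x-y|^{2-n}$. For $u$ harmonic on $B(y,2)$, put*
$$\mathcal Tu(y)=\int\nabla\chi_y\cdot\big(u\nabla\mathcal K(\cdot,y)-\mathcal K(\cdot,y)\nabla u\big).$$
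*If $\mathcal T(\mathcal K(\cdot,0))(y)=0$ for all $|y|>3$, then $\mathcal K=0$.*

*Proof.* Let $\mu_y=-\Delta\big((1-\chi_y)\mathcal K(\cdot,y)\big)$. This function is supported in $B(y,2)$ and is bounded uniformly in $y$. We have
$$\mathcal Tu(y)=\int u\,\mu_y,\qquad \mathcal K(\cdot,y)=\Gamma*\mu_y\ \text{ off }B(y,2).$$
If $u$ is a harmonic polynomial, then $\mathcal Tu$ is harmonic on $\mathbb R^n$, because the cutoff can be frozen locally in $y$.

Suppose $\mathcal K\neq0$. The Taylor expansion of $\Gamma$ shows that $\mathcal T$ does not annihilate all harmonic polynomials. Let $m$ be the least degree of a harmonic polynomial $u$ with $\mathcal Tu\not\equiv0$.

If $u$ is harmonic of degree at most $m$, then $u-u(\cdot-y)$ has degree less than $m$. Hence $\mathcal Tu(y)=\int u(x-y)\mu_y(x)\,dx$. This is bounded in $y$, so it is constant by Liouville's theorem. There is therefore a nonzero real harmonic polynomial $Y$, homogeneous of degree $m$, with $\mathcal Tu=Y(\partial)u$ for all such $u$.

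By Taylor's formula, if $u$ is harmonic on $B(y,\rho)$ and $\rho\ge4$, then
$$\mathcal Tu(y)=Y(\partial)u(y)+O\Big(\rho^{-m-1}\sup_{B(y,\rho)}|u|\Big). \tag{6.3}$$
Apply this at $y=0$ to $u=\Gamma(x-\cdot)$. For large $|x|$,
$$\mathcal K(x,0)=(-1)^mY(\partial)\Gamma(x)+O(|x|^{1-n-m}).$$
The error is harmonic, so this expansion may be differentiated. Now apply (6.3) to $u=\mathcal K(\cdot,0)$, with $\rho=|y|/2$ large:
$$0=(-1)^mY(\partial)^2\Gamma(y)+O(|y|^{1-n-2m}).$$

The first term is homogeneous of degree $2-n-2m$, so it vanishes for $y\ne0$. Taking Fourier transforms, $Y(\xi)^2/|\xi|^2$ is a polynomial. Since $|\xi|^2$ is irreducible, it divides $Y$. This is impossible for a nonzero harmonic polynomial. ∎

### The size of the singularity

Let $M(r)=\sup_{|x-y|=r}|K(x,y)|$. Then $0<M(r)\le Cr^{-m_0}$ for $r\le1$ and some $m_0$. Since $K(\cdot,y)$ tends to zero at infinity, comparison with $G_1(\cdot,y)$ gives
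$$|K(x,y)|\le C\,r^{n-2}M(r)\,|x-y|^{2-n}\qquad\text{for }|x-y|\ge r. \tag{6.4}$$

We claim that
$$\liminf_{r\to0}r^{n-2}M(r)<\infty. \tag{6.5}$$
Suppose instead that $r^{n-2}M(r)\to\infty$. By the polynomial bound, there are $r_k\to0$ with $M(r_k/2)\le2^{m_0+1}M(r_k)$. Choose points $y_k$ and unit vectors $e_k$ such that the functions
$$\mathcal K_k(x,y)=\frac{K(y_k+r_kx,\ y_k+r_ky)}{M(r_k)}$$
satisfy $|\mathcal K_k(e_k,0)|\ge1/2$. By (6.4) with $r=r_k/2$, we have $|\mathcal K_k|\lesssim|x-y|^{2-n}$ for $|x-y|\ge1/2$.

Pass to a subsequence. By vanishing mean oscillation, $\gamma_j(y_k+r_k\,\cdot)$ converges in $L^2_{\rm loc}$ to a positive constant for $j=1,2$. By the interior Hölder and Caccioppoli estimates, $\mathcal K_k$ converges on $\{|x-y|>1/2\}$, locally uniformly and weakly in $H^1_{\rm loc}$ in each variable. The limit $\mathcal K$ is nonzero, harmonic in each variable, and bounded by $C|x-y|^{2-n}$.

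For fixed $|y|>3$, rescaling (6.2) gives
$$\int\gamma_1(y_k+r_kx)\,\nabla\chi_y\cdot\big(\mathcal K_k(\cdot,0)\nabla\mathcal K_k(\cdot,y)-\mathcal K_k(\cdot,y)\nabla\mathcal K_k(\cdot,0)\big)\,dx=O\Big(\big(r_k^{n-2}M(r_k)\big)^{-2}\Big).$$
The right side tends to zero, so $\mathcal T(\mathcal K(\cdot,0))(y)=0$. This contradicts Lemma 6 and proves (6.5).

### Conclusion

By (6.4) and (6.5), $|K(x,y)|\lesssim|x-y|^{2-n}$ for all $x\ne y$. So (6.1) applies at every $y$, and (6.2) becomes
$$K(y,y')=G_2(y,y').$$
The kernel $(x,y)\mapsto K(y,x)$ has the same properties with the indices $1$ and $2$ exchanged. Hence $K=G_1$ as well.

Thus $G_1=G_2$, and so $L_1=L_2$ as operators from $\dot H^1$ to $\dot H^{-1}$. This means that
$$\int(\gamma_1-\gamma_2)|\nabla u|^2=0\qquad\text{for all }u\in C_c^\infty(\mathbb R^n).$$
Take $u=k^{-1}e^{ikx_1}\phi$ with $\phi\in C_c^\infty$, and let $k\to\infty$. We get $\int(\gamma_1-\gamma_2)|\phi|^2=0$ for every $\phi$. Therefore $\gamma_1=\gamma_2$, which proves Theorems A and B. ∎
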